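\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\def\CC{{\mathbb C}}
\def\AA{{\mathbb A}}
\def\OO{{\mathcal O}}
\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\pp{{\mathfrak p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Local cohomology supported on the diagonal]
{Local cohomology supported on the diagonal\\ of an arbitrary normal variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

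\begin{abstract}
Let $X=\Spec R$ be a normal complex variety of dimension~$d$, and let
$\Delta\subset R\otimes R$ be the ideal of the diagonal. We prove that
the single module $H^d_\Delta(R\otimes R)$ has finite Bass numbers if and
only if $X$ has quotient singularities. No grading, group action, or
restriction on the singular locus is assumed. As an application, we prove
that $X$ is smooth if and only if its diagonal is locally a set-theoretic
complete intersection. Bass numbers control differential operators but not
their symbols, so part of the proof is a passage from one to the other
through positive characteristic.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bass numbers count the summands in a minimal injective resolution, so their
finiteness is the first thing needed to describe a module by injectives.
The local cohomology of a regular ring containing a field has finite Bass
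numbers \cite{HS,Lyu}, but Hartshorne found an infinite-dimensional socle
over a three-dimensional quadric cone \cite{Har}. Helm and Miller explained
this example in terms of semigroups, and proposed classifying the
singularities over which infinite Bass numbers occur
\cite[Section~8]{HM1}. The same problem motivated their algorithms for
injective resolutions and local cohomology \cite{HM2}. Here we carry out
the classification for all normal complex singularities, provided that a
singularity may be multiplied by itself.

Let $R$ be a normal domain of finite type over~$\CC$, of dimension
$d\geq1$. Set $X=\Spec R$ and $A=R\otimes_\CC R$, and let $\Delta$ be the
kernel of the multiplication $A\to R$. We say that $X$ has \textbf{quotient
singularities} if each point has an \'etale neighborhood $U/G$, where $U$
is smooth and affine and the finite group $G$ acts freely in codimension
one.

\begin{thm}\label{t:bass}
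The following are equivalent.
\begin{enumerate}
\item $X$ has quotient singularities.
\item For every $n\geq1$ and every ideal $I\subset R^{\otimes n}$, all of
the modules $H^i_I(R^{\otimes n})$ have finite Bass numbers.
\item $H^d_\Delta(A)$ has finite Bass numbers at all maximal ideals.
\item $H^d_\Delta(M)$ has finite Bass numbers at all maximal ideals, for
some finitely generated $A$-module $M$ whose localization $M_\Delta$ is
free and nonzero.
\end{enumerate}
\end{thm}

Thus Lyubeznik's finiteness theorem extends to no product-closed class of
normal singularities beyond the quotient singularities. By part~(4), using
the canonical module as coefficients does not help. Some operation such as
the product must be allowed, since the local cohomology of a normal surface
always has finite Bass numbers \cite{DM}.

The diagonal of $X$ is locally cut out by $d$ equations as a scheme exactly
when $X$ is smooth; this is the Jacobian criterion. Our second theorem says
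that the scheme structure is irrelevant.

\begin{thm}\label{t:smooth}
The following are equivalent.
\begin{enumerate}
\item $X$ is smooth.
\item Locally on $X\times X$, the diagonal is cut out set-theoretically by
$d$ equations.
\item $H^i_\Delta(A)=0$ for all $i>d$.
\end{enumerate}
\end{thm}

Both theorems come from one statement about differential operators. Let
$X^\circ$ be the smooth locus of~$X$, and $K$ the fraction field of~$R$.
Write $D$ and $D_K$ for the rings of differential operators on $X^\circ$
and on~$K$.

\begin{defn}\label{d:art}
An $R$-subbimodule $H\subseteq D$ is \textbf{full} if $KH=D_K$. It is
\textbf{fiberwise Artinian} if $H/\mm H$ is an Artinian right $R$-module
for each maximal ideal $\mm\subset R$.
\end{defn}

\begin{thm}\label{t:main}
If $D$ contains a full, fiberwise Artinian bimodule, then $X$ has quotient
singularities.
\end{thm}

Section~\ref{s:ops} produces such a bimodule from Bass numbers, and
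extracts finitely many identities among operators from it.
Section~\ref{s:symbols} reduces these identities modulo a prime. There
operators have reduced traces and norms, which are functions on the
cotangent bundle. The result is a pair of estimates for the ring $B$ of
regular functions on $T^*X^\circ$. Section~\ref{s:sympl} deduces that $B$
is finitely generated, that $\Spec B$ is symplectic, and that its fibers
over $X$ have dimension at most~$d$. Section~\ref{s:covers} turns this
bound into a smooth cover of~$X$. Theorems~\ref{t:bass} and~\ref{t:smooth}
are proved in Section~\ref{s:diag}.

\subsection*{Historical context}

The implication (1)$\Rightarrow$(2) in Theorem~\ref{t:bass} is known: it
follows from \cite{Lyu} by passing to a direct summand \cite{NB,Put}. The
closest earlier converse is the theorem of Helm and Miller that the finely
graded local cohomology over an affine semigroup ring always has finite
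Bass numbers exactly when the cone is simplicial \cite{HM1}. Its proof is
polyhedral. Other infinite behavior has been found example by example, most
recently over ramified regular rings \cite{Ma} and for supports \cite{BM}.

Local cohomology along the diagonal computes the derived functors of
differential operators of Smith and Van den Bergh \cite{SV,Jef}. Ben-Zvi
and Nevins \cite{BN} called a Cohen--Macaulay variety \emph{good} when the
higher derived functors vanish, and showed that cuspidal quotients of
smooth varieties are good. Cohomological dimension depends only on the
support of the coefficient module, so Theorem~\ref{t:smooth} implies that
normal good varieties are smooth.

Several of our tools are borrowed. Differential operators in
characteristic~$p$ form an Azumaya algebra \cite{BMR}, and using this to
answer questions in characteristic zero is an idea familiar from
\cite{BK}. Lemma~\ref{l:cartier} is an explicit form of uniform global
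generation for test ideals \cite{Mus}. For cones, Mallory related operators
of negative degree to positivity of the tangent bundle \cite{Mal}, and
ampleness of that bundle is the subject of Mori's theorem \cite{Mor} and
its orbifold version \cite{LZ}. Without a grading these results do not
apply, and we use symplectic geometry instead. Fu and Liu studied when
affine closures of cotangent bundles are symplectic \cite{FL}. Our bound on
fibers follows Matsushita's idea for Lagrangian fibrations \cite{Mat} and
uses Kaledin's stratification \cite{Kal}.

\subsection*{Conventions and notation}

We regard $A$-modules as $R$-bimodules. The ring
$$
B=\Gamma(T^*X^\circ,\OO)=\bigoplus_{j\geq0}B_j,\qquad
B_j=\Gamma(X^\circ,\Sym^jT),
$$
has $B_0=R$, and each $B_j$ is a finitely generated reflexive $R$-module.
On $T^*X^\circ$ we have the tautological $1$-form~$\lambda$, the symplectic
form $\omega=d\lambda$, and the volume form $\sigma=\omega^d/d!$. Fix
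$x_1,\ldots,x_d\in R$ and $0\neq r\in R$ such that the $x_i$ are \'etale
coordinates on $\{r\neq0\}$ and the derivations $r\,\partial/\partial x_i$
preserve~$R$. In particular $r$ vanishes on $\Sing X$. The symbol of
$\partial/\partial x_i$ is~$\xi_i$, so $r\xi_i\in B_1$.

A divisorial valuation of $K$ or of $\CC(T^*X^\circ)$ is \textbf{punctual}
if it is nonnegative on $R$ and its center on $X$ is a closed point. For a
punctual valuation $v$ of~$K$, with valuation ring $\OO_v$ and residue
field~$\kappa$, choose a uniformizer $t=u_1$ and units $u_2,\ldots,u_d$
whose residues form a transcendence basis of~$\kappa$. The commuting
derivations $\theta_i=u_i\,\partial/\partial u_i$ preserve $\OO_v$. Set
$$
D_v=\bigoplus_\alpha\OO_v\theta^\alpha\subset D_K .
$$
This is a ring, $tD_v=D_vt$, and $v(Pg)\geq v(g)$ for $P\in D_v$ and
$g\in K$. If $\eta_i$ is the symbol of $\theta_i$, then
$\CC(T^*X^\circ)=K(\eta)$ and
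$$
\lambda=\sum_i\eta_i\,\frac{du_i}{u_i},\qquad
\sigma=\pm\bigwedge_i\frac{du_i}{u_i}\wedge\bigwedge_i d\eta_i .
$$

A punctual valuation $w$ of $K(\eta)$ restricts to a positive multiple of a
punctual valuation $v$ of~$K$; we say that $w$ \textbf{lies over}~$v$. We
write $|f|=e^{-w(f)}$. The \textbf{Gauss norm} over $v$ is
$|\sum c_\alpha\eta^\alpha|_G=\max|c_\alpha|$. It comes from a punctual
valuation. We use the same notation for operators
$\sum c_\alpha\theta^\alpha$.

\section{Differential operators from Bass numbers}\label{s:ops}

Only the first two results of this section involve local cohomology.

\begin{lemma}\label{l:koszul}
If a $\Delta$-torsion $A$-module $N$ has finite Bass numbers at
$\nn=\mm\otimes R+R\otimes\mm$, then $N/\mm N$ is Artinian.
\end{lemma}
\begin{proof}
The terms of a minimal injective resolution $J^\bullet$ of $N$ are sums of
hulls $E(A/P)$ with $P\supseteq\Delta$. Let $y$ be a finite list of
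generators of~$\mm$, acting on the left. If $P\neq\nn$, then some $y_i$
acts bijectively on $E(A/P)$. Hence the Koszul complex of $y$ on $N$ is
quasi-isomorphic to the total Koszul complex of $y$ on
$\Gamma_\nn J^\bullet$. The terms of the latter are Artinian, and $N/\mm N$
is one of its cohomology modules.
\end{proof}

\begin{prop}\label{p:bimod}
Let $M$ be a finitely generated $A$-module with $M_\Delta$ free and
nonzero. If $H^d_\Delta(M)/\mm H^d_\Delta(M)$ is Artinian for
every~$\mm$, then $D$ contains a full, fiberwise Artinian bimodule.
\end{prop}
\begin{proof}
By duality on the infinitesimal neighborhoods of the diagonal,
$H^d_\Delta(A)$ restricts over $X^\circ$ to the sheaf of differential
operators from $\Omega^d$ to~$\OO$; see \cite{BN}. Precomposing with
multiplication by $dx_1\wedge\cdots\wedge dx_d$ gives a bimodule map
$H^d_\Delta(A)\to D$ that becomes an isomorphism after inverting~$r$.
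Choose a map $M\to A$ that is surjective at~$\Delta$, and let $H$ be the
image of $H^d_\Delta(M)\to H^d_\Delta(A)\to D$. It is fiberwise Artinian.
It is full because localizing a $\Delta$-torsion module at $\Delta$ is the
same as applying $K\otimes_R-$.
\end{proof}

From now through Section~\ref{s:covers}, assume that $H\subseteq D$ is full
and fiberwise Artinian. This assumption passes to principal open subsets
of~$X$.

\begin{prop}\label{p:relations}
Let $v$ be a punctual valuation of~$K$. For each $i$ there is an identity
\begin{equation}\label{eq:rel}
\theta_i^{\,l}+\sum_{a<l}c_a\theta_i^{\,a}\ =\ tQ+t\sum_jg_jP_j
\end{equation}
with $c_a,g_j\in\OO_v$, with $Q\in D_v$, and with finitely many $P_j\in D$.
\end{prop}
\begin{proof}
Let $\mm$ be the center of~$v$, and set $L=\OO_vH\subset D_K$. Since
$\mm\subset t\OO_v$, the module $L/tL$ is a quotient of
$\kappa\otimes_\CC H/\mm H$. The module $H/\mm H$ is $\mm$-torsion on the
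right, with finite-dimensional socle. Therefore $L/tL$ is Artinian over
$\kappa\otimes_\CC R$.

For $n\in\mathbb Z$, let $V_n$ be the image of $L\cap t^nD_v$ in $L/tL$.
These form a descending chain of submodules, and $V_n\mm\subseteq V_{n+1}$.
Hence $V_n/V_{n+1}$ has finite dimension over $\kappa$ for all~$n$, and it
vanishes for $n\gg0$.

Now filter $D_v$ by $F^j=(D_v\cap t^jL)+tD_v$. The union of the $F^j$ is
$D_v$, because $H$ is full. Left multiplication by $t^{-j}$ gives
$$
F^j/F^{j+1}\cong
\frac{D_v\cap t^jL}{(D_v\cap t^{j+1}L)+(tD_v\cap t^jL)}
\cong V_{-j}/V_{-j+1}.
$$
So $F^j=D_v$ for $j\ll0$, and $D_v/F^1$ has finite dimension over~$\kappa$.
A linear dependence among the powers of $\theta_i$ in this quotient
is~\eqref{eq:rel}.
\end{proof}

The identities \eqref{eq:rel} depend on~$v$. We also need one identity that
does not.

\begin{prop}\label{p:bernstein}
After replacing $X$ by a principal open neighborhood of a given closed
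point, there are $P_0\in D$ and $e\geq0$ with $P_0(r^{e+1})=r^e$.
\end{prop}
\begin{proof}
Let $\mm$ be the given point and $v$ a punctual valuation centered there.
The ideals $J_n=\{P(r^n)\mid P\in D\}$ of $R$ form a descending chain, and
each is stable under~$D$. Choose $g\in J_n$ of minimal value $\mu=v(g)$,
and apply \eqref{eq:rel} for $i=1$ to~$g$. The right side has value greater
than~$\mu$, while $\theta_1^ag\equiv\mu^ag$ modulo~$t^{\mu+1}$. So $\mu$ is
a root of a fixed monic polynomial over~$\kappa$. It follows that $\mu$ is
bounded independently of~$n$, and some power of $\mm$ contains none of
the~$J_n$.

By Chevalley's lemma, the ideal $J=\bigcap_nJ_n\widehat R$ of the
$\mm$-adic completion is nonzero. It is stable under the derivations
$r\,\partial/\partial x_i$, and hence so is each minimal prime $\pp$ of $J$
\cite{Sei}. If $r\notin\pp$, these induce $d$ linearly independent
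derivations of $\widehat R/\pp$. That is impossible, since $\widehat R/\pp$
is finite over a power series ring in fewer than $d$ variables. Thus
$r^e\in J$ for some~$e$, and so $r^e\in J_{e+1}R_\mm$.
\end{proof}

\section{Symbols from differential operators}\label{s:symbols}

In this section and the next, assume that $X$ has been shrunk as in
Proposition~\ref{p:bernstein}. Let $m_0\geq1$ bound the order of~$P_0$, and
set $k_0=4dm_0$. For a punctual valuation $w$ of $K(\eta)$, define
$$
\beta_k(w)=\max\{|b|^{1/j}\mid b\in B_j,\ 1\leq j\leq k\}
\quad\text{and}\quad\beta(w)=\sup_k\beta_k(w).
$$
The maximum is attained on $R$-module generators of $B_1,\ldots,B_k$. We
state the main result of the section first.

\begin{prop}\label{p:estimates}
Let $v$ be a punctual valuation of~$K$.
\begin{enumerate}
\item There is $\varepsilon>0$ such that, for all punctual $w$ over~$v$ and
all $k\geq1$,
$$
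\max_i|\eta_i|\leq|t|^\varepsilon\,|r|^{-2d/k}\,\beta_k(w).
$$
\item If $v(r)>0$, then $|b|_G\geq|r|^{-1/(2m_0)}$ for some homogeneous
$b\in B$ of degree at most~$k_0$.
\end{enumerate}
\end{prop}

Although $\varepsilon$ varies with~$v$, the other exponents do not. This
uniformity will give finite generation of~$B$.

\subsection{Reduction to positive characteristic}\label{sub:red}

Fix $v$, $w$, and~$k$. Realize $v$ and $w$ by prime divisors on smooth
varieties. Spread out the following over a finitely generated subring
of~$\CC$: these varieties and divisors; $X$ and $X^\circ$; the functions
$r,x_i,u_i$; generators of $B_1,\ldots,B_k$; the operator~$P_0$; and the
identities~\eqref{eq:rel}. Pass to the geometric fiber over a sufficiently
general closed point, of characteristic~$p$. By the usual constructibility
theorems we may assume the following.
\begin{itemize}
\item $X$ remains normal and integral, and $X^\circ$ remains smooth with
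complement of codimension at least two.
\item The modules $B_1,\ldots,B_k$ remain reflexive. So their generators
generate the corresponding modules of sections on the reduction
of~$X^\circ$.
\item The divisors remain prime, $w$ lies over~$v$, and the $u_i$ are
\'etale coordinates at the generic point of the divisor of~$v$.
\item Any prescribed finite set of rational functions keeps its values.
\end{itemize}
In particular $|r|$, $|t|$, $|\eta_i|$, $|P_0|_G$, and $\beta_k(w)$ are
unchanged. The number $\beta(w)$ may change.

Until Section~\ref{sub:back}, all notation refers to the reduction. In
particular, $B$ is the ring of all regular functions on the reduction of
$T^*X^\circ$. The ring $D$ consists of all global crystalline differential
operators on~$X^\circ$, that is, sections of the enveloping algebra of the
tangent sheaf. It contains the reductions of $P_0$ and of the~$P_j$.

\begin{lemma}\label{l:cartier}
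In the reduction, $\beta(w)\leq|r|^{-2d/k}\beta_k(w)$.
\end{lemma}
\begin{proof}
Let $f\in B_j$ with $j\geq1$. Let $q$ be a large power of~$p$, and set
$n=\lfloor qk/j\rfloor$. Expand
$$
f^n=\sum h_{\alpha\gamma}^{\,q}\,x^\gamma\xi^\alpha,
\qquad0\leq\alpha_i,\gamma_i<q .
$$
Each nonzero $h_{\alpha\gamma}$ is homogeneous in $\xi$, of degree
$(nj-|\alpha|)/q\leq k$. Since $\sigma$ trivializes the canonical bundle of
$T^*X^\circ$, the trace of the $q$th power Frobenius defines a map
$\Phi:B\to B$. In coordinates, $\Phi$ extracts the $q$th root of the
coefficient of $\prod_i(x_i\xi_i)^{q-1}$. Therefore
$$
r^dh_{\alpha\gamma}=
\Phi\Big(r^{dq}f^n\prod_ix_i^{q-1-\gamma_i}\xi_i^{q-1-\alpha_i}\Big)\in B .
$$
Write $\beta_k=\beta_k(w)$. We get
$|h_{\alpha\gamma}|^q\leq|r|^{-dq}\beta_k^{\,nj-|\alpha|}$. Also
$|x_i|\leq1$ and $|\xi_i|\leq|r|^{-1}\beta_k$. Hence
$|f|^n\leq|r|^{-2dq}\beta_k^{\,nj}$. Take $(nj)$th roots and let
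$q\to\infty$.
\end{proof}

\subsection{Reduced traces and norms}

The sheaf of crystalline operators is an Azumaya algebra of rank $p^{2d}$
over its center, and the center is the sheaf of $p$th powers of functions
on $T^*X^\circ$ \cite[Theorem~2.2.3]{BMR}. At the generic point the center
is $Z=K^p[\theta_1^p-\theta_1,\ldots,\theta_d^p-\theta_d]$, with
$\theta_i^p-\theta_i$ corresponding to~$\eta_i^p$. The elements
$u^a\theta^\alpha$ with $0\leq a_i,\alpha_i<p$ form a $Z$-basis of~$D_K$.

Consequently each $P\in D$ has a reduced trace and a reduced norm in~$B$.
They satisfy
\begin{equation}\label{eq:deg}
\deg\Trd P\leq\ord P\quad\text{and}\quad\deg\Nrd P\leq p^d\ord P .
\end{equation}
Indeed, the basis above is compatible with the order filtration. So the
$i$th coefficient of the characteristic polynomial of multiplication by $P$
has degree at most $i\ord P$. That polynomial is the $p^d$th power of the
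reduced characteristic polynomial.

\begin{lemma}\label{l:trace}
Let $m\geq1$ bound the orders of all of the operators $Q$ and $P_j$ in the
identities~\eqref{eq:rel}. In the reduction,
$\max_i|\eta_i|\leq|t|^{1/m}\beta(w)$.
\end{lemma}
\begin{proof}
Let $\tau=\max_i|\eta_i|$, and fix a real $\rho>1$ with $|t|\rho^m<1$.
Adjoin a variable $s$ to $K(\eta)$, and extend the absolute value to the
resulting field $K'$ so that $|s|=\rho/\tau$. Map $Z$ to $K'$ by
substituting $s\eta$ for~$\eta$. Then $E=D_K\otimes_ZK'$ is a central
simple $K'$-algebra. Give it the norm
$$
\Big\|\sum c_{a\alpha}u^a\theta^\alpha\Big\|
=\max|c_{a\alpha}|\,|u^a|\,\rho^{|\alpha|},\qquad c_{a\alpha}\in K'.
$$
Each $g\in K$ can be written $\sum g_a^pu^a$ with $|g|=\max|g_a^pu^a|$.
Hence left multiplication by $g$ satisfies $\|gy\|\leq|g|\,\|y\|$. The
relations $\theta_iu^a=u^a(\theta_i+a_i)$ and
$\theta_i^p=\theta_i+(s\eta_i)^p$ give $\|\theta_iy\|\leq\rho\|y\|$. Choose
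$i$ with $|\eta_i|=\tau$. For this $i$ the second relation gives
$\|\theta_i^py\|=\rho^p\|y\|$, and therefore
\begin{equation}\label{eq:isom}
\|\theta_iy\|=\rho\|y\|\quad\text{for all }y\in E .
\end{equation}

Set $S=\max(1,|s|\beta(w))$, which is finite by Lemma~\ref{l:cartier}.
By~\eqref{eq:deg}, the image in $E$ of any $P\in D$ has reduced trace of
absolute value at most $S^{\ord P}$. The image of $D$ spans~$E$, since $D$
contains $R$ and the $r\,\partial/\partial x_j$. Choose a basis of $E$ from
this image. Pairing against it with the nondegenerate reduced trace form
shows that
$$
\mu=\sup_{0\neq P\in D}\|P\|\,S^{-\ord P}
$$
is finite. Pick $y\in D$ with $\|y\|S^{-\ord y}\geq\mu/\rho>0$. Since
$P_jy\in D$, we have $\|P_jy\|\leq\rho S^m\|y\|$ for all~$j$.

Multiply \eqref{eq:rel}, for the chosen~$i$, on the right by~$y$.
By~\eqref{eq:isom} the left side has norm $\rho^l\|y\|\geq\|y\|$. The right
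side has norm at most $|t|\max(\rho^m,\rho S^m)\|y\|$. As $|t|\rho^m<1$, we
conclude that $|t|\rho S^m\geq1$. In particular $S>1$, so
$S=\rho\beta(w)/\tau$. Thus $\tau\leq\rho\,(|t|\rho)^{1/m}\beta(w)$. Now
let $\rho\to1$.
\end{proof}

\begin{lemma}\label{l:norm}
In the reduction, $|\Nrd P|_G=|P|_G^{\,p^d}$ for all nonzero $P\in D_K$.
\end{lemma}
\begin{proof}
The claim holds for $P=t$, because $t^p$ is central. So we may assume
$P\in D_v\smallsetminus tD_v$. The ring $D_v$ is free over
$Z_v=\OO_v^p[\theta^p-\theta]$, and right multiplication by $P$ has
determinant $(\Nrd P)^{p^d}$. The ring $D_v/tD_v$ is a domain, since its
associated graded ring is $\kappa[\eta]$. Hence right multiplication by $P$
is injective on each $t^jD_v/t^{j+1}D_v$, and so on $D_v/t^pD_v$. Its
determinant is therefore nonzero in the domain $Z_v/t^pZ_v$. This says that
$|\Nrd P|_G=1$.
\end{proof}

\subsection{Return to characteristic zero}\label{sub:back}

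\begin{proof}[Proof of Proposition~\ref{p:estimates}]
For part~(1), take $\varepsilon=1/m$ with $m$ as in Lemma~\ref{l:trace}.
Given $w$ and~$k$, reduce as in Section~\ref{sub:red} and combine
Lemmas~\ref{l:trace} and~\ref{l:cartier}. The resulting inequality involves
only quantities that the reduction preserves.

For part~(2), let $w$ be the Gauss valuation and $k=k_0$. Since
$|P_0g|\leq|P_0|_G|g|$ for all $g\in K$, the identity $P_0(r^{e+1})=r^e$
gives $|P_0|_G\geq|r|^{-1}$. In the reduction, Lemma~\ref{l:norm} and
\eqref{eq:deg} show that some homogeneous component $f$ of $\Nrd P_0$ has
degree at most $m_0p^d$ and satisfies $|f|_G\geq|r|^{-p^d}>1$. The degree
of $f$ is positive, since elements of $R$ have norm at most~$1$. So
$\beta(w)\geq|r|^{-1/m_0}$ in the reduction. Lemma~\ref{l:cartier} gives
$\beta_{k_0}(w)\geq|r|^{-1/(2m_0)}$, and this holds in characteristic zero
as well. An element $b$ attaining $\beta_{k_0}(w)$ is as required.
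\end{proof}

\section{Symplectic varieties from symbols}\label{s:sympl}

We work over $\CC$ again, with the assumptions of Section~\ref{s:symbols}.

\begin{prop}\label{p:sympl}
The algebra $B$ is finitely generated. The variety $Y=\Spec B$ has
canonical singularities, and every fiber of $Y\to X$ over a closed point
has dimension at most~$d$.
\end{prop}

For a divisorial valuation $w$ of $K(\eta)$, normalized to have value
group~$\mathbb Z$, let $\Omega_w^{\log}$ be the free $\OO_w$-module spanned
by the forms $df/f$. The coefficient of $\sigma$ on a generator of the top
exterior power of $\Omega_w^{\log}$ has value $a(w)=1+\ord_w\sigma$. A form
in $\mm_w\Omega_w^{\log}$ is regular along the divisor of $w$ and restricts
to zero on it.

\subsection{Finite generation}

Set $c=1/(4m_0k_0)$ and $k_1=8d^2m_0k_0$.

\begin{lemma}\label{l:volume}
If $w$ is punctual, $w(r)>0$, and $w\geq0$ on $B_1,\ldots,B_{k_1}$, then
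$a(w)\geq c\,w(r)$.
\end{lemma}
\begin{proof}
Let $\rho=\max(1,|\eta_1|,\ldots,|\eta_d|)$.
Proposition~\ref{p:estimates}(1) gives $\rho\leq|r|^{-2d/k_1}$. For
$f\in K[\eta]$,
$$
df\wedge\bigwedge_j\frac{du_j}{u_j}\wedge\bigwedge_{j\neq i}d\eta_j
=\pm\frac{\partial f}{\partial\eta_i}\,\sigma ,
$$
and so $|\partial f/\partial\eta_i|\,e^{-a(w)}\leq|f|\rho^{d-1}$. With
$\gamma=\max(1,\rho^de^{a(w)})$, iteration gives
$|\partial^\alpha f|\,\rho^{|\alpha|}\leq|f|\gamma^{|\alpha|}$.

Apply this to the element $b$ of Proposition~\ref{p:estimates}(2). By
Taylor's formula, the coefficient of $\eta^\alpha$ in $b$ is
$\sum_{\alpha'}(\partial^{\alpha+\alpha'}b)(-\eta)^{\alpha'}/(\alpha!\,\alpha'!)$.
Since $|b|\leq1$ and $\deg b\leq k_0$, we get
$$
1<|r|^{-1/(2m_0)}\leq|b|_G\leq\gamma^{k_0}.
$$
Hence $\gamma=\rho^de^{a(w)}$, and
$e^{-a(w)}\leq\rho^d|r|^{2c}\leq|r|^{c}$.
\end{proof}

Call a subalgebra $B'\subseteq B$ \textbf{large} if it is finitely
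generated, normal, and contains $B_0,\ldots,B_{k_1}$. Every finite subset
of $B$ lies in a large subalgebra. The preimage of $X^\circ$ in $\Spec B'$
is $T^*X^\circ$, since $B_1$ generates the tangent sheaf of~$X^\circ$.

\begin{lemma}\label{l:sigma}
If $B'$ is large, then $\sigma$ is regular on every resolution of
$\Spec B'$.
\end{lemma}
\begin{proof}
Suppose $\sigma$ has a pole along a prime divisor $F$ of a resolution. Then
$F$ lies over $\Sing X$, so $r$ vanishes on~$F$. At a general closed point
of~$F$, choose coordinates $z_1,\ldots,z_{2d}$ with $F=\{z_1=0\}$. The
monomial valuation $w$ with weights $(N,1,\ldots,1)$ is punctual and
nonnegative on~$B'$. It has $w(r)\geq N$ and $a(w)\leq2d-1$. For $N\gg0$
this contradicts Lemma~\ref{l:volume}.
\end{proof}

\begin{lemma}\label{l:fg}
The algebra $B$ is finitely generated, $Y=\Spec B$ has canonical
singularities, and $\sigma$ generates its canonical sheaf.
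\end{lemma}
\begin{proof}
For large~$B'$, let $\Sigma(B')$ be the set of divisorial valuations $w$
that are nonnegative on~$B'$, are centered over $\Sing X$, and have
$\ord_w\sigma=0$. A regular volume form on a smooth variety vanishes along
every exceptional divisor over that variety. So by Lemma~\ref{l:sigma}, all
members of $\Sigma(B')$ are divisors on one resolution, and they are finite
in number. Enlarging $B'$ can only shrink $\Sigma(B')$. Choose $B'$ so that
this set is minimal. Then each of its members is nonnegative on all of~$B$.

By \cite{BCHM} (see \cite[Theorem~1.31]{Kol}), there is a projective
birational morphism $Y^c\to\Spec B'$, an isomorphism over the smooth locus,
such that $Y^c$ has canonical singularities and $K_{Y^c}$ is relatively
ample. The divisor of $\sigma$ on $Y^c$ is effective by
Lemma~\ref{l:sigma}, and it is ample. Its complement $Y$ is therefore
affine. It contains $T^*X^\circ$, so $\Gamma(Y,\OO)\subseteq B$. Every
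prime divisor of $Y$ either meets $T^*X^\circ$ or belongs to $\Sigma(B')$,
so $B\subseteq\Gamma(Y,\OO)$.
\end{proof}

\subsection{Dimensions of fibers}

\begin{lemma}\label{l:lambda}
If $w$ is punctual and nonnegative on~$B$, then
$\lambda\in\mm_w\Omega^{\log}_w$. Moreover, $\lambda$ is regular on every
resolution of~$Y$.
\end{lemma}
\begin{proof}
Letting $k\to\infty$ in Proposition~\ref{p:estimates}(1) gives
$|\eta_i|\leq|t|^\varepsilon<1$ for all~$i$. This proves the first claim,
since $\lambda=\sum\eta_i\,du_i/u_i$.

Suppose $\lambda$ has a pole along a prime divisor of a resolution. At a
general closed point of it, choose coordinates $z_j$ in which the divisor
is $\{z_1=0\}$. Then $\lambda=z_1^{-n}\sum g_j\,dz_j$ with $n\geq1$ and
some $g_j$ a unit. Let $w$ be the order of vanishing at the point. The
forms $dz_j/z_j$ are a basis of $\Omega_w^{\log}$, and the coefficient
$z_1^{-n}g_jz_j$ has value at most~$0$. This contradicts the first claim.
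\end{proof}

Thus $\omega$ is regular on resolutions of~$Y$. It is nondegenerate on the
smooth locus of $Y$ by Lemma~\ref{l:fg}. In other words, $Y$ is a
symplectic variety \cite{Bea}.

Kebekus \cite[Theorem~5.2]{Keb} constructed a pullback of reflexive forms
along any morphism from a smooth variety to a log terminal variety such
as~$Y$. It is compatible with composition, and it is the usual pullback
wherever the morphism lands in the smooth locus. Write $\omega_S$ for the
pullback of $\omega$ to a smooth locally closed subvariety $S\subset Y$.
The next lemma is essentially contained in \cite{Kal}; we include the
argument.

\begin{lemma}\label{l:isotropic}
If $W\subset Y$ is smooth, irreducible, and locally closed, and
$\omega_W=0$, then $\dim W\leq d$.
\end{lemma}
\begin{proof}
Set $Y_0=Y$ and $Y_{i+1}=\Sing Y_i$, with reduced structure. After
shrinking~$W$, it lies in a connected component $S$ of some
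$Y_i\smallsetminus Y_{i+1}$. It suffices to show that $\omega_S$ is
nondegenerate.

For $f\in B$, the vector field $\delta$ defined on the smooth locus by
$\iota_\delta\omega=df$ extends to a derivation of~$B$, by normality. It is
tangent to $S$ \cite{Sei}, and it lifts to the functorial resolution
$\pi:\widetilde Y\to Y$ \cite[Corollary~4.7]{GKK}. The lift preserves
$\pi^{-1}(\overline S)$, so it is tangent to a component $F$ of this set
that dominates~$S$. Restrict the identity
$\iota_\delta\pi^*\omega=\pi^*df$ to a smooth open subset of~$F$. The
result says that $\iota_\delta\omega_S-df|_S$ pulls back to zero there.
Hence $\iota_\delta\omega_S=df|_S$. The forms $df|_S$ span the cotangent
space at every point of~$S$, so $\omega_S$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sympl}]
By Lemma~\ref{l:fg}, only the bound on fibers remains. Let $W$ be the
smooth locus of an irreducible component of a fiber. Choose a prime
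divisor~$F$, on a smooth birational model over~$Y$, that dominates~$W$. Its
valuation is punctual and nonnegative on~$B$. By Lemma~\ref{l:lambda}, the
form $\lambda$ restricts to zero on~$F$, and hence so does
$\omega=d\lambda$. Therefore $\omega_W=0$, and Lemma~\ref{l:isotropic}
applies.
\end{proof}

\section{Smooth covers from symplectic varieties}\label{s:covers}

Fix a closed point $x\in X$. Let $\OO$ be the henselization of its local
ring, and let $U\subseteq\Spec\OO$ be the preimage of~$X^\circ$. The
complement of $U$ has codimension at least two, and the same is true on
every finite normal cover. The two lemmas in this section use only the
normality of~$X$.

\begin{lemma}\label{l:frame}
Suppose $f_1,\ldots,f_d\in\Gamma(U,\Sym^kT)$, with $k\geq1$, have no common
zero on $T^*U$ outside the zero section. Then $\Omega^1_U$ becomes trivial
on the preimage of $U$ in some finite normal cover of $\Spec\OO$.
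\end{lemma}
\begin{proof}
Let $\OO^+$ be the integral closure of $\OO$ in an algebraic closure of its
fraction field. It is local, with maximal ideal $\mm^+$ and residue
field~$\CC$. Let $U^+$ be the preimage of~$U$, so that $\OO^+$ is the ring
of functions on~$U^+$. Let $N$ be the $\OO^+$-module of sections of the
pullback of $\Omega^1_U$ to~$U^+$. For $s\in N$, write $\bar f(s)\in\CC^d$
for the residue of $(f_1(s),\ldots,f_d(s))$. The morphism
$f:T^*U\to U\times\AA^d$ is finite, flat, and surjective. We make two
observations.

\emph{First, $\bar f:N\to\CC^d$ is surjective.} Indeed, for $c\in\CC^d$,
the scheme $f^{-1}(U\times\{c\})$ is finite and surjective over~$U$. So it
receives a $U$-morphism from~$U^+$.

\emph{Second, if $\bar f(n)=0$, then $\bar f(s+n)=\bar f(s)$.} Indeed,
$f_i(\zeta+\zeta')-f_i(\zeta)$ is a sum of functions $g$ on
$T^*U\times_UT^*U$, each homogeneous of positive degree in~$\zeta'$.
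Consider the characteristic polynomial of such a $g$ for the finite flat
map $f\times f$ to $U\times\AA^{2d}$. Its nonleading coefficients lie in
$\OO[f(\zeta),f(\zeta')]$ and are homogeneous of positive degree
in~$\zeta'$. They therefore take values in $\mm^+$ at $(s,n)$, and so
does~$g$.

We now construct $s_1,\ldots,s_d\in N$ such that $\bar f(\sum c_is_i)\neq0$
for all nonzero $c\in\CC^d$. Suppose $s_1,\ldots,s_j$ have the
corresponding property, with $j<d$. The polynomial map
$c\mapsto\bar f(\sum_{i\leq j}c_is_i)$ from $\CC^j$ to $\CC^d$ is not
surjective. By the first observation we can choose $s_{j+1}$ with
$\bar f(s_{j+1})$ outside its image. If $n=s_{j+1}+\sum_{i\leq j}c_is_i$
had $\bar f(n)=0$, then the second observation would give
$\bar f(s_{j+1})=\bar f(-\sum_{i\leq j}c_is_i)$, a contradiction. By
homogeneity, $s_1,\ldots,s_{j+1}$ have the required property.

The resultant of the $d$ forms $f_j(\sum c_is_i)\in\OO^+[c]$ is thus a
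unit. Hence the $s_i$ are linearly independent at every point of~$U^+$.
They are defined on a finite normal cover.
\end{proof}

\begin{lemma}\label{l:descend}
In Lemma~\ref{l:frame}, the cover can be chosen Galois and \'etale
over~$U$.
\end{lemma}
\begin{proof}
Enlarge the cover to a Galois one, $\Spec\OO_1$, with group~$\Gamma$. The
ring $\OO_1$ is local. The sections of the pullback of $\Omega_U^1$ form a
free $\OO_1$-module $N_1$ with a semilinear action of~$\Gamma$. Choose a
$\Gamma$-stable vector space complement $V$ to $\mm_1N_1$, so that
$N_1=\OO_1\otimes_\CC V$.

An element of the inertia group of a height one prime $\pp$ acts trivially
on the fiber $\kappa(\pp)\otimes V$, because the bundle is pulled back
from~$U$. So it lies in the kernel $\Gamma_0$ of the action on~$V$.
Therefore $\OO_1^{\Gamma_0}$ is unramified over $\OO$ in codimension one,
and it is \'etale over $U$ by purity of the branch locus. A basis of $V$
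descends to this cover and trivializes the bundle there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $x\in X$ have maximal ideal~$\mm$, and shrink $X$ as in
Proposition~\ref{p:bernstein}. By Proposition~\ref{p:sympl}, the graded
$\CC$-algebra $B/\mm B$ is finitely generated of dimension at most~$d$. So
there are $f_1,\ldots,f_d$ in some $B_k$ with $B/(\mm B+fB)$
finite-dimensional. By Nakayama's lemma, $B_j\subseteq fB$ locally at~$\mm$
for some $j>0$. Hence the $f_i$ satisfy the hypothesis of
Lemma~\ref{l:frame}.

By Lemma~\ref{l:descend}, there are an affine \'etale neighborhood $X'$
of~$x$ and a normal finite Galois cover $X''\to X'$, \'etale over the
smooth locus, such that $X''$ has free tangent sheaf. Let $Y''$ be the
normalization of $Y\times_XX'$ in the function field of the cotangent
bundle of~$X''$. The bound on fibers shows that $Y\smallsetminus T^*X^\circ$
has codimension at least two. This has two consequences.

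First, $Y''\to Y\times_XX'$ is \'etale in codimension one, so $Y''$ is log
terminal \cite[Proposition~5.20]{KM}. Second, the functions on the affine
variety $Y''$ are exactly those on the preimage of $T^*X^\circ$, which is a
trivial vector bundle. So $Y''\cong X''\times\AA^d$, and $X''$ is log
terminal.

A log terminal variety with locally free tangent sheaf is smooth
\cite[Theorem~6.1]{GKKP}. Thus $X'$ is the quotient of the smooth variety
$X''$ by a finite group acting freely in codimension one.
\end{proof}

\section{Local cohomology supported on the diagonal}\label{s:diag}

We drop the standing assumption on $H$ and prove the first two theorems of
the Introduction.

\begin{proof}[Proof of Theorem~\ref{t:bass}]
The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are immediate. The
implication (4)$\Rightarrow$(1) follows from Lemma~\ref{l:koszul},
Proposition~\ref{p:bimod}, and Theorem~\ref{t:main}.

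For completeness we recall the proof of (1)$\Rightarrow$(2). Products of
quotient singularities are quotient singularities, so we may take $n=1$.
Bass numbers are unchanged by \'etale base change, so we may take $R=S^G$
with $S$ regular and $G$ finite. Localize at a prime of~$R$, with residue
field~$\kappa$. The module $H^i_I(R)$ is a direct summand of
$N=H^i_{IS}(S)$, and there is a spectral sequence
$$
\Ext^a_S(\Tor_b^R(\kappa,S),N)\Rightarrow\Ext_R^{a+b}(\kappa,N).
$$
The Tor modules have finite length, and $N$ has finite Bass numbers
over~$S$ \cite{Lyu}. So every term has finite length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
Only (3)$\Rightarrow$(1) needs proof. Under~(3), the functors $H^i_\Delta$
vanish on all $A$-modules for $i>d$, so $H^d_\Delta$ is right exact. Hence
$$
H^d_\Delta(A)/\mm H^d_\Delta(A)\cong H^d_\Delta(A/\mm A)\cong H^d_\mm(R),
$$
which is Artinian. By Proposition~\ref{p:bimod} and Theorem~\ref{t:main},
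the variety $X$ has quotient singularities.

Suppose $U/G$ is an \'etale neighborhood of a singular point. The preimage
$W$ of the diagonal in $U\times U$ satisfies $H^i_W(\OO_{U\times U})=0$ for
$i>d$. It contains $W_1\cup W_2$ as an open and closed subset, where $W_1$
is the diagonal of $U$ and $W_2$ is the union of the graphs of the
nonidentity elements of~$G$. The intersection $W_1\cap W_2$ is nonempty,
because the action is not free. It has codimension at least two in~$W_1$.

Localize at a generic point of $W_1\cap W_2$. This gives a regular local
ring $(S,\nn)$ of dimension $e\geq d+2$. The Hartshorne--Lichtenbaum
theorem gives $H^e_{W_1}(S)=H^e_{W_2}(S)=0$. By the Mayer--Vietoris
sequence, $H^{e-1}_W(S)$ surjects onto $H^e_\nn(S)\neq0$. Since $e-1>d$,
this is a contradiction.
\end{proof}

\begin{example}
For a normal affine semigroup ring $\CC[Q]$, the module
$H^d_\Delta(\CC[Q\oplus Q])$ has finite Bass numbers exactly when $Q$ is
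simplicial. This is the dividing line found in \cite{HM1}, now detected by
one binomial ideal.

Theorem~\ref{t:bass} applies equally without a torus. A normal complete
intersection with an isolated singularity of dimension at least three has
simply connected link, so it is not a quotient singularity. Hence
$H^d_\Delta(A)$ has an infinite Bass number for every such singularity.
This includes the factorial quadric $z_1^2+\cdots+z_5^2=0$, as well as all
of the hypersurfaces whose links are topological spheres.
\end{example}

\begin{remark}
Theorem~\ref{t:smooth} needs both normality and characteristic zero. The
diagonal of a cuspidal curve has cohomological dimension one. In
characteristic~$p$, the surface $z^p=xy$ is normal and singular, yet its
diagonal is cut out set-theoretically by $x-x'$ and $y-y'$. We do not know
the correct form of Theorem~\ref{t:bass} in positive characteristic.
\end{remark}

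\begin{remark}
Theorem~\ref{t:bass} classifies singularities, not pairs $(R,I)$. It does
not say which individual ideals of a given singular ring have local
cohomology with infinite Bass numbers. Nor does it determine the rings for
which part~(2) holds with $n=1$ alone.
\end{remark}

\end{document}
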